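\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Theorem~\ref{main}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\al}{\alpha}
\newcommand{\da}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\ta}{\theta}
\newcommand{\om}{\omega}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Dimension of Cremer Julia sets]
{Cremer Julia sets of rational maps have Hausdorff dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
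We prove that the Julia set of every rational map with a Cremer
periodic point has Hausdorff dimension two. Moreover, in each
neighborhood of that point the limit set of a single critical orbit has
infinite Hausdorff measure for all the gauge functions
$t^2\log\log\cdots\log(1/t)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a rational map of degree at least two and let $J_f$ be its
Julia set. A point $p$ of period $n$ is \emph{irrationally neutral} if
$(f^n)'(p)=e^{2\pi i\al}$ with $\al$ irrational. It is a \emph{Cremer
point} if in addition $f^n$ is not linearizable near $p$. Julia sets are
usually studied through models. For example, if a polynomial has a
connected Julia set and no irrationally neutral points, then by Kiwi
\cite{kiwi} its Julia set admits a monotone semiconjugacy onto a
non-degenerate locally connected continuum. Blokh and Oversteegen
\cite{bo} showed that a Cremer point can destroy this picture entirely:
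for a quadratic polynomial with a fixed Cremer point, every monotone map
of the Julia set onto a locally connected continuum is constant.

Without a model it is hard to determine even the size of the Julia set.
For a generic quadratic Cremer polynomial the Hausdorff dimension is two
(compare \cite{shi}), and Milnor \cite[Problem 7]{mil92} asked about the
dimension and area of arbitrary Cremer Julia sets. Buff and Ch\'eritat
\cite{bc} constructed quadratic Cremer Julia sets of positive area; see
also \cite{bbco, qq}. The closest result to ours is due to Cheraghi,
DeZotti and Yang \cite{cdy}. They proved that the post-critical set of
$e^{2\pi i\al}z+z^2$ has dimension two if all partial quotients of $\al$
are large and $\al$ is not a Herman number. Their proof rests on the a
priori bounds of Inou and Shishikura. Bounds without arithmetic
restrictions have since been found for quadratic polynomials \cite{dl}
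and for a special class of polynomials of higher degree \cite{dlz}, but
these do not cover general rational maps. Some global input is to be
expected, because Biswas \cite{bis} constructed non-linearizable germs
whose invariant continua (hedgehogs) have dimension one.

In this paper we determine the dimension for all rational maps, all
periods and all rotation numbers. Write $\om(c)$ for the limit set of
the orbit of $c$, and $B(z,t)$ for a spherical disk. Let $\log^*x$ be
the least $n\ge0$ such that the $n$-th iterate of $\exp$ takes $1$ to a
number at least $x$. Our main result is the following.

\begin{mainthm}
If a rational map $f$ of degree at least two has a Cremer point $p$,
then $J_f$ has Hausdorff dimension two. More precisely, there are a
critical point $c$ and a number $A>1$ such that for every neighborhood
$V$ of $p$ the set $J_f\cap\om(c)\cap V$ carries a Borel probability
measure $\mu$ with
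\[
\mu(B(z,t))\le C_V\,t^2A^{\log^*(1/t)}\qquad\text{for all $z$ and all }0<t<1.
\]
\end{mainthm}

The function $A^{\log^*x}$ grows more slowly than every iterated
logarithm. Hence $J_f\cap\om(c)\cap V$ has infinite Hausdorff measure
for each gauge function $t^2\log\log\cdots\log(1/t)$. To our knowledge
this is new even in the setting of \cite{cdy}. We do not decide whether
the area of $J_f$ is always positive.

The argument of \cite{bo} is built on a Cantor set $F$ of external
angles whose impressions all contain the Cremer point, and one of which
contains the critical point \cite{gmo}. The union of these impressions
is a forward invariant continuum, so it contains $\om(c)$. By
Theorem~\ref{main} it has dimension two, although $F$ has dimension zero
\cite{bs}.

We use no a priori bounds near the critical points. We renormalize the
germ at $p$ by the gluing method of Yoccoz \cite{yoc}, allowing the
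domain to be bounded by a closed orbit of an approximating vector field.
The only global input is Lemma~\ref{double}: for all renormalizations
$g$, the function $g(z)-z$ satisfies one and the same doubling
inequality. Its proof combines the Wiman--Valiron method \cite{hay} with
Fatou's principle that every attracting petal contains a critical orbit.
Related consequences of the finiteness of the set of critical values
were found by Dudko, Luo and Zhang \cite{dlz} and by Geyer \cite{gey} in
their work on the Brjuno condition; we do not use them. The measure is
built from nested squares as in McMullen \cite{mcm}. The idea of
applying this construction along a tower of renormalizations comes from
\cite{cdy}.

\section{Main Theorem}

Put $\D_r=\{|z|<r\}$, $\D=\D_1$, $\D^*=\D\setminus\{0\}$,
$\HH=\{\im\zeta>0\}$ and $\Exp(\zeta)=e^{2\pi i\zeta}$. The
\emph{height} of a point is its imaginary part. A \emph{conformal} map
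is an injective holomorphic or antiholomorphic map $\ta$, and $|\ta'|$
is its stretching factor. Squares are closed and have sides parallel to
the axes; $2Q$ is the square concentric with $Q$ and twice as large.

Let $\cS$ be the class of univalent maps $g:\D\to\C$ with $g(0)=0$ and
$g'(0)=e^{2\pi i\al}$, where $\al=\al(g)\in(0,1/2)$ is irrational. For
$g\in\cS$ we write $\da(z)=g(z)-z$ and $M(r)=\max_{|z|=r}|\da(z)|$. By
the Koebe distortion theorem, for $|z|\le1/5$ we have $|g(z)|\le2|z|$
and
\begin{equation}\label{koebe}
|\da(z)|\le C|z|(\al+|z|),\quad |\da'(z)|\le C(\al+|z|),\quad
|\da''(z)|\le C.
\end{equation}
Until the proof of Theorem~\ref{main}, $f$ is a rational map of degree
at least two with $K$ critical values such that $f|_\D\in\cS$. The
letters $\ka$ and $C$ denote positive constants which depend only on $K$
and may change from line to line.

Let $g\in\cS$ and $T=1/\al(g)>2$. An \emph{$\e$-chart} for $g$ is a
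holomorphic map $\chi:\HH\to\D_{1/10}\setminus\{0\}$ with the following
two properties.
\begin{itemize}
\item[(C1)] We have $\chi(\tau)=\chi(\tau')$ if and only if
$\tau-\tau'\in T\Z$. The function $\chi(\tau)e^{-2\pi i\al\tau}$ has a
finite non-zero limit as $\im\tau\to\infty$, and $|\chi'|\le\pi|\chi|$.
\item[(C2)] For $\im\tau>1$ we have $g\circ\chi=\chi\circ G$, where
$G(\tau)=\tau+1+e(\tau)$, the function $e$ is holomorphic and
$T$-periodic, and $\int_0^T|e(x+iy)|\,dx\le\e^2$ for all $y>1$.
\end{itemize}
We always assume that $\e$ is smaller than a suitable absolute constant.
If $\im\tau\ge5$, then the maximum of $|e|+|e'|$ on the disk of radius
$2$ about $\tau$ is at most $C$ times the integral of $|e|$ over the
disk of radius $3$ about $\tau$. Summing this over the points $\tau+j$
and using induction on $|j|$, we get
\begin{equation}\label{orbit}
|G^j(\tau)-\tau-j|\le C\e,\qquad |(G^j)'(\tau)-1|\le C\e
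\end{equation}
for $\im\tau\ge5$ and $|j|\le2T/\e$. The periodic function $e$ has a
small limit as $\im\tau\to\infty$. Since $g'(0)=e^{2\pi i\al}$, this
limit belongs to $T\Z$, so it is zero. For $x\in[-1,1]$ put
\[
\Pi=\{-T/\e<\re\tau<5,\ \im\tau>10\},\qquad
S_x=\{\tau\in\Pi:\re G^{-1}(\tau)<x\le\re\tau\}.
\]
The first lemma is a version of the construction of \cite{yoc}.

\begin{lemma}\label{renorm}
Given an $\e$-chart for $g$, there exist a univalent map
$\Phi:\Pi\to\C$ and a univalent map $g_1:\D\to\C$ with $g_1(0)=0$ and
$g_1'(0)=e^{-2\pi iT}$ such that the following holds.
\begin{enumerate}
\item We have $\Phi\circ G=\Phi+1$ where both sides are defined, and
\[
|\Phi'-1|\le C\e,\qquad |\im\Phi(\tau)-(\im\tau-20)|\le C\e\im\tau .
\]
\item For $x\in[-1,1]$ and $w\in\D^*$ there is a unique $\tau\in S_x$
with $\Exp\Phi(\tau)=w$, and the map $\si_x(w)=\chi(\tau)$ is injective.
If $g_1(w)\in\D^*$, then the $g$-orbit of $\si_x(w)$ first returns to
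$\si_x(\D^*)$ at the point $\si_x(g_1(w))$, and it stays in $\chi(\HH)$
until then.
\end{enumerate}
\end{lemma}

\begin{proof}
On the half-strip $0\le x\le1$, $y\ge6$ define
$I(x+iy)=x+iy+x\,e(iy)$. This map is $C\e$-close to the identity in
$C^1$, and $I(1+iy)=G(iy)$. Extend its Beltrami coefficient periodically
in $x$, and by zero for $y<6$. Let $W$ be the quasiconformal
homeomorphism of $\C$ with this coefficient which fixes $0$ and $1$. It
commutes with the translation by $1$. For each $b$, the map
$W(\,\cdot+b)-W(b)$ fixes $0$ and $1$ and has a coefficient of size
$O(\e)$. Hence $|W(a)-W(b)-(a-b)|\le C\e$ for $|a-b|\le3$.

Put $\Phi=W\circ I^{-1}+\mathrm{const}$. This map is holomorphic and
satisfies $\Phi(G(iy))=\Phi(iy)+1$. By \eqref{orbit} the equation
$\Phi\circ G=\Phi+1$ extends it holomorphically to the $1$-neighborhood
of $\Pi$, and there $|\Phi(a)-\Phi(b)-(a-b)|\le C\e$ for $|a-b|\le1$.
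Cauchy's estimate gives $|\Phi'-1|\le C\e$ on $\Pi$. Since $\Pi$ is
convex, $\Phi$ is univalent. Choose the constant so that $\Phi(20i)=0$.
The estimate of $\im\Phi$ follows on the imaginary axis by integration,
and elsewhere from \eqref{orbit}. This proves (1). The coefficient of
$W$ tends to zero as $y\to\infty$, so the same argument shows that
$\Phi'\to1$ as $\im\tau\to\infty$ with $\re\tau$ bounded.

Let $a$ be the integer nearest to $T$. The map $R=G^a-T$ commutes with
$G$. Therefore $\Phi\circ R\circ\Phi^{-1}$, defined on
$\Phi(\{|\re\tau|<4,\ \im\tau>15\})$, commutes with the translation by
$1$ and extends to a holomorphic map $F$ on $\HH$. We have
$|F'-1|\le C\e$, so $F$ is univalent, and $F(\zeta)-\zeta\to a-T$ as
$\im\zeta\to\infty$. Define $g_1$ by $g_1\circ\Exp=\Exp\circ F$.

By (1), every $w\in\D^*$ equals $\Exp\Phi(\tau)$ for some $\tau$ near
the imaginary axis with $\im\tau>15$. Real parts increase along
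$G$-orbits, so the orbit of $\tau$ meets $S_x$ exactly once. Together
with the univalence of $\Phi$ this gives the existence and uniqueness in
(2), and $\si_x$ is injective by (C1). If $\tau\in S_x$ corresponds to
$w$, then its forward orbit meets $S_x+T$ at a single time $j\ge1$, and
does not meet $S_x+T\Z$ at the times $1,\dots,j-1$. The point
$G^j(\tau)-T\in S_x$ lies on the $G$-orbit of $R(\tau)$, so it
corresponds to $g_1(w)$. Applying $\chi$ completes the proof.
\end{proof}

If $g_1\notin\cS$, we conjugate $g_1$ by $w\mapsto\ol w$ and compose
$\Phi$ with the reflection $\zeta\mapsto-\ol\zeta$. Then $g_1\in\cS$,
part (2) of the lemma remains true, and part (1) is true up to this
reflection. A \emph{renormalization of $f$} is a map obtained from
$f|_\D$ by applying this construction finitely many times (possibly zero
times), with arbitrary charts.

A \emph{transition map} from $g_1$ to $g$ is a branch $\ta$ of
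$\Exp^{-1}\circ\chi\circ\Phi^{-1}$, restricted to a subset of
$\HH\cap\Phi(\Pi\cap\{\re\tau<0\})$. For $\zeta$ in this set, the
$g$-orbit of $\Exp\ta(\zeta)$ stays in $\chi(\HH)$ until it reaches
$\si_0(\Exp\zeta)$. Call two points \emph{related} for a map in $\cS$ if
they lie on a common orbit segment contained in $\D_{1/10}$. By
Lemma~\ref{renorm}(2) and the injectivity of $g$, transition maps have
the following properties, and so do their compositions.
\begin{itemize}
\item[(T1)] If $\Exp\zeta$ and its first $n$ images under $g_1$ lie in
$\D_{1/10}$, then so do $\Exp\ta(\zeta)$ and its first $n$ images under
$g$.
\item[(T2)] If $\Exp\zeta$ and $\Exp\zeta'$ are related for $g_1$, then
$\Exp\ta(\zeta)$ and $\Exp\ta(\zeta')$ are related for $g$.
\end{itemize}

Next we represent every renormalization as a first return map of $f$.

\begin{lemma}\label{return}
Let $g$ be a renormalization of $f$ and let $E\subset\HH$ be a domain of
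diameter at most $1/4$. There is an injective map $s:\D^*\to\D^*$,
conformal on $\Exp E$, such that for $0<|w|<1/10$ the $f$-orbit of
$s(w)$ first returns to $s(\D^*)$ at the point $s(g(w))$.
\end{lemma}

\begin{proof}
For $g=f|_\D$ take the identity. Suppose that $g$ comes from $g_0$ by
means of a chart $\chi$, and that the lemma holds for $g_0$. By
Lemma~\ref{renorm}(1), an integer translate of $E$ has the form
$\Phi(E')$, where $E'$ meets $S_0$ and has diameter less than $1/3$.
Choose $x\in[-1,1]$ so that $E'$ lies in the interior of $S_x$. Then
$\si_x$ is conformal on $\Exp E$. Since $|\chi'|\le\pi|\chi|$, we have
$\si_x(\Exp E)=\Exp E_0$ for a domain $E_0\subset\HH$ of diameter less
than $1/6$. Let $s_0$ be the map given by the lemma for $g_0$ and $E_0$.
By Lemma~\ref{renorm}(2), the map $s=s_0\circ\si_x$ has the required
properties.
\end{proof}

The following lemma is where the critical values of $f$ enter. If it
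failed, some renormalization would have more attracting petals than $f$
has critical orbits.

\begin{lemma}\label{double}
For every renormalization $g$ of $f$ we have $M(4r)\le CM(r)$ for all
$0<r\le10^{-4}$.
\end{lemma}

\begin{proof}
The function $\ph(t)=\log M(e^t)$ is convex. Let $\ph'$ be its right
derivative. It suffices to bound $\ph'(t_0)$, where $t_0=\log10^{-3}$.
Suppose that there is a sequence of pairs $(f,g)$, with the same $K$,
for which $\nu_0=\ph'(t_0)\to\infty$. We omit the index of the sequence.
All limits below refer to it, and we pass to subsequences freely.

\smallskip
\emph{A local model.} Put $\Lambda=\nu_0^{1/4}$ and
$t_{i+1}=t_i+2\Lambda/\ph'(t_i)$. As long as $\ph'$ grows by a factor
greater than $1+\Lambda^{-2}$ at each step, we have
$t_i-t_0\le2\Lambda(1+\Lambda^2)/\nu_0=o(1)$. Since $\ph'$ is bounded on
$[t_0,t_0+1]$, this cannot go on forever. Thus there are $\nu\ge\nu_0$
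and $t_*\in[t_0,t_0+1]$ such that
$\nu\le\ph'\le(1+\Lambda^{-2})\nu$ on
$[t_*-\Lambda/\nu,\ t_*+\Lambda/\nu]$. Choose $z_*$ with
$|z_*|=e^{t_*}$ and $|\da(z_*)|=M(|z_*|)$. The function
\[
e^{-\xi}\,\da(z_*e^{\xi/\nu})/\da(z_*)
\]
equals $1$ at $\xi=0$, and its modulus is at most $e^{1/\Lambda}$ for
$|\re\xi|\le\Lambda$. By Montel's theorem and the maximum principle it
tends to $1$ locally uniformly in $\C$.

Put $\eta=\nu|\da(z_*)/z_*|>0$. By convexity and \eqref{koebe} we have
$e^\nu M(|z_*|)\le M(e|z_*|)\le C|z_*|$, so $\eta\to0$. Rotate $z_*$ by
a suitable angle of size at most $\pi/\nu$. Then in the coordinate $\xi$
given by $z=z_*e^{\xi/\nu}$ the map $g$ takes the form
\[
\tilde g(\xi)=\xi+\eta\,e^{\xi}(1+o(1)),
\]
locally uniformly in $\C$. For $k=0,\dots,K$ and $\re\tau>0$ put
$\xi_k(\tau)=(2k+1)\pi i-\log\tau$. The images of these maps (the
petals) are pairwise disjoint. In the coordinate $\tau=-e^{-\xi}$ the
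map $\tilde g$ is $\tau\mapsto\tau+\eta(1+o(1))$. Hence, with
$n=\lceil3/\eta\rceil$,
\begin{equation}\label{flow}
\tilde g^{\,j}(\xi_k(\tau))=\xi_k(\tau+j\eta+o(1)),\qquad 0\le j\le n,
\end{equation}
uniformly in $j$ and on compact subsets of $\{\re\tau>0\}$.

\smallskip
\emph{Passing to the plane of $f$.} Let $E$ be a disk of diameter $1/4$
centered at a point of $\Exp^{-1}(z_*)$, and let $s$ be given by
Lemma~\ref{return}. The map $\psi(\xi)=s(z_*e^{\xi/\nu})$ is conformal
for $|\xi|<\nu/2$. Conjugating $f$ by a similarity, which may reverse
orientation, we may assume that $\psi$ is holomorphic with $\psi(0)=0$
and $\psi'(0)=1$. By the Koebe theorem $\psi$ tends to the identity
locally uniformly.

For $\xi$ in the disk $B=\{|\xi|<10K+10\}$ let $N(\xi)$ be the first
return time of $\psi(\xi)$ to $s(\D^*)$, so that
$f^{N(\xi)}(\psi(\xi))=\psi(\tilde g(\xi))$. We claim that $N$ is
constant. Some value $q$ is taken on an uncountable set. Then
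$f^q\circ\psi=\psi\circ\tilde g$ on $B$ by the identity theorem, and so
$N\le q$. If $N(\xi)<q$ at some point, then $N<q$ near this point,
because the image of $\psi$ is an open subset of $s(\D^*)$. Then some
value $j<q$ is also taken on an uncountable set. This gives
$f^j\circ\psi=f^q\circ\psi$, which is impossible as $f$ has degree at
least two. Thus $N\equiv q$.

\smallskip
\emph{Every petal contains a critical value of $f^{nq}$.} Let
$\Delta=\{|\tau-3|<2\}$. Suppose that for some $k$, along a subsequence,
$\psi(\xi_k(\Delta))$ contains no critical value of $f^{nq}$. By
\eqref{flow}, on a fixed disk about $\tau=9/2$ there is a holomorphic
solution $h$ of
\[
f^{nq}\circ h=\psi\circ\xi_k
\]
which converges uniformly to $\xi_k(\tau-3)$. By our assumption $h$
extends to an injective meromorphic function on $\Delta$. Being
injective, these functions omit a fixed disk outside a smaller
neighborhood of $9/2$. So they form a normal family on $\Delta$. A limit
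function is meromorphic on $\Delta$ and coincides with
$(2k+1)\pi i-\log(\tau-3)$ near $9/2$. This is impossible, because
$3\in\Delta$.

\smallskip
\emph{Counting.} Each of the $K+1$ sets $\psi(\xi_k(\Delta))$ therefore
contains a point $f^i(v)$, where $v$ is a critical value of $f$ and
$0\le i<nq$. Two of them use the same $v$. Hence there are $k\ne k'$,
points $\xi\in\xi_k(\Delta)$ and $\xi'\in\xi_{k'}(\Delta)$, and a time
$0\le m<nq$ with $f^m(\psi(\xi))=\psi(\xi')\in s(\D^*)$. However, up to
time $nq$ the orbit of $\psi(\xi)$ visits $s(\D^*)$ only at the points
$\psi(\tilde g^{\,j}(\xi))$ with $0\le j\le n$. By \eqref{flow} all the
points $\tilde g^{\,j}(\xi)$ lie in the $k$-th petal, while $\xi'$ does
not. This contradicts the injectivity of $\psi$.
\end{proof}

We now show that if the rotation number is small, then at every large
height a definite proportion of the plane lies deep inside the domain of
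a further renormalization.

\begin{lemma}\label{finger}
The following holds if $\rho>0$ is small enough in terms of $K$. Let $g$
be a renormalization of $f$ with $\al(g)\le\rho$. Let $Q$ be a square of
side $3$ whose center has height $y$, where $r=e^{-2\pi y}\le\rho$. Then
there are a renormalization $g_1$, a number $t\ge\ka/\rho$, a square
$P\subset\{\im\zeta\ge t\}$ of side $t$, and a conformal transition map
$\ta$ from $g_1$ to $g$ which maps $P$ into the interior of $Q$ and
satisfies $\ka/t\le|\ta'|\le C/t$ on $P$.
\end{lemma}

\begin{proof}
On $\D_{4r}$ we have $|\da'|\le C\rho$. Put $\lambda(b)=\log(1+b)/b$,
with $\lambda(0)=1$, and consider the holomorphic vector field
\[
X(z)=\da(z)\,\lambda(\da'(z)),\qquad z\in\D_{4r}.
\]
Then $X'(0)=2\pi i\al$ and $|\da|/2\le|X|\le2|\da|$. By
Lemma~\ref{double}, the function $Y(z)=X(rz)/M(r)$ is bounded by $C$ on
$\D_4$, and $\max_{|z|=1}|Y|\ge1/2$. Such functions form a compact
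family which does not contain $0$. Hence there is
$\ka_1=\ka_1(K)\in(0,1/4)$ such that for some $u\in[1/2,1]$
\begin{equation}\label{annulus}
|X(z)|\ge\ka_1M(r)\quad\text{whenever}\quad
\bigl||z|-ur\bigr|\le\ka_1r .
\end{equation}
Also, on $\D$ the function $Y'/Y$ is the sum of a bounded function and
of a bounded number of terms $1/(z-z_i)$. Therefore
\begin{equation}\label{integral}
\iint_{\D_r}|X'/X|\,dx\,dy\le Cr .
\end{equation}

The field $X$ is linearizable at $0$. So for large $\im\tau$ the
equation $\chi'=X(\chi)$ has a $T$-periodic solution which is a
univalent function of $e^{2\pi i\al\tau}$ tending to $0$ as
$\im\tau\to\infty$. Continue it to the largest upper half-plane on which
$|\chi|<ur$. By Liouville's theorem this is not the whole plane. Since
$X$ is holomorphic on $\D_{4r}$, the solution extends across the
boundary line, and by maximality and periodicity $|\chi|=ur$ at some
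point of this line. After a translation we may assume that the
half-plane is $\HH$ and that $|\chi(0)|=ur$.

We claim that $\chi$ is an $\e$-chart with $\e=C\sqrt\rho$. By
uniqueness of solutions $X(\chi)$ never vanishes, so $\chi\ne0$.
Likewise, if $\chi(\tau)=\chi(\tau')$, then
$\chi(\tau+iv)=\chi(\tau'+iv)$ for all $v>0$, and hence
$\tau-\tau'\in T\Z$. Finally $|\chi'/\chi|\le C\rho$ by \eqref{koebe}.
This proves (C1).

To prove (C2), let $z=\chi(\tau)$ with $\im\tau>1$, and put
$d=\da(z)\ne0$ and $b=\da'(z)$. By \eqref{koebe}, for $0\le v\le1$
\[
X(z+vd)=d\,(1+vb)\,\lambda(b)\,(1+O(|d|)).
\]
Since $\int_0^1(1+vb)^{-1}dv=\lambda(b)$, integration along the segment
from $z$ to $g(z)$ gives
\[
\int_z^{g(z)}\frac{dw}{X(w)}=1+e(\tau),\qquad |e(\tau)|\le C|X(z)| .
\]
The path $v\mapsto\tau+\int_z^{z+vd}dw/X(w)$ stays close to
$[\tau,\tau+1]$, so it lies in $\HH$. By uniqueness of solutions, $\chi$
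maps it onto that segment. Thus $g(\chi(\tau))=\chi(\tau+1+e(\tau))$.
For $v>1$ the curve $\gamma=\chi([0,T]+iv)$ is a Jordan curve in $\D_r$
tangent to $X$. The function $\ol X/|X|$ is bounded, and its
$\ol\partial$-derivative has modulus $|X'/X|/2$. By Green's formula and
\eqref{integral},
\[
\int_0^T|X(\chi(x+iv))|\,dx=\Bigl|\oint_\gamma\frac{\ol X}{|X|}\,dz\Bigr|
\le\iint_{\D_r}|X'/X|\,dx\,dy\le Cr .
\]
Hence $\int_0^T|e(x+iv)|\,dx\le C\rho$, and the claim follows. Let
$\Phi$ and $g_1$ be given by Lemma~\ref{renorm}.

Put $t=\ka_1r/(100M(r))$. By Cauchy's estimate and \eqref{koebe} we have
$4\al r\le M(r)\le C\rho r$, so $\ka/\rho\le t\le T/100$. The disk $U$
of radius $t$ about $-2t+2it$ therefore lies in $\Pi\cap\{\re\tau<0\}$,
and $\chi$ is injective on it. Since $|\chi'|\le2M(r)$ on $\HH$, we have
$|\chi-\chi(0)|\le\ka_1r/10$ on $U$. By \eqref{annulus} it follows that
on $U$
\[
r/4\le|\chi|\le r,\qquad \ka_1M(r)\le|\chi'|\le2M(r).
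\]
So a branch of $\Exp^{-1}\circ\chi$ on $U$ has derivative comparable to
$1/t$, and its image has diameter less than $1/2$ and heights between
$y$ and $y+1/4$. We can choose the branch whose image is in the interior
of $Q$. By Lemma~\ref{renorm}(1), the square $P$ of side $t$ centered at
$\Phi(-2t+2it)$ lies in $\Phi(U)\cap\{\im\zeta\ge t\}$. This completes
the proof.
\end{proof}

A \emph{box of height $R$} is a pair $(g,Q)$, where $g$ is a
renormalization of $f$ and $Q$ is a square of side $3$ with
$2Q\subset\{\im\zeta\ge R\}$. The next lemma removes the restriction on
the rotation number.

\begin{lemma}\label{step}
There is $R_0=R_0(K)$ with the following property. For every box $(g,Q)$
of height $R\ge R_0$ there are finitely many boxes $(g_i,Q_i)$ of height
$e^{R/20}$ and conformal maps $\ta_i:2Q_i\to Q$ with pairwise disjoint
images such that each $\ta_i$ is a composition of transition maps
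leading from $g_i$ to $g$, and
\[
|\ta_i'|\le e^{-R/20},\qquad \sum_i\area\ta_i(Q_i)\ge\ka .
\]
\end{lemma}

\begin{proof}
Put $\rho=e^{-R/10}$ and $h=R/8$, so that $e^{-2\pi h}\le\rho^7$. If a
map in $\cS$ has rotation number $\al>\rho$, then for each real $b$ the
map
\begin{equation}\label{linear}
\chi(\tau)=\Exp(b+ih+\al\tau)
\end{equation}
is a $\rho^2$-chart for it. Indeed, (C1) is clear. The map differs from
the rotation by a factor $1+O(|z|)$, so $|e|\le C\rho^7/\al$, and the
integral in (C2) is at most $C\rho^5\le\rho^4$.

We construct renormalizations $g^{(k)}$ with rotation numbers $\al_k$,
numbers $A_k$, and conformal maps $L_k$ on $Q$. Start with $g^{(0)}=g$,
$A_0=1$ and $L_0=\mathrm{id}$. Stop as soon as $A_k\ge1/\rho$ or
$\al_k\le\rho$. Otherwise choose $b$ so that $L_k(Q)$ lies in the strip
$b-\rho^{-2}<\re\zeta<b$, renormalize $g^{(k)}$ by means of the chart
\eqref{linear} to obtain $g^{(k+1)}$ and $\Phi$, and put
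\[
L_{k+1}=\Phi\Bigl(\frac{L_k-b-ih}{\al_k}\Bigr),\qquad
A_{k+1}=\frac{A_k}{\al_k}.
\]
Since $A_k\ge2^k$, there are fewer than $R$ steps.

Let us check by induction that this is well defined. By
Lemma~\ref{renorm}(1) we have $L_k'=A_k(1+O(k\rho^2))$, up to a
reflection. So before we stop, $L_k(Q)$ has diameter less than $5/\rho$,
and $b$ can be chosen. If $y_k$ is the least height in $L_k(Q)$, then by
the same lemma
\[
y_{k+1}\ge(1-C\rho^2)(y_k-h-11)/\al_k .
\]
Hence, for $R$ large,
\[
y_k/A_k\ge(1-C\rho^2)^kR-2(h+11)\ge R/2 .
\]
Thus the argument of $\Phi$ always lies in $\Pi\cap\{\re\tau<0\}$, and
$L_k^{-1}$ is a composition of transition maps.

Suppose that we stop at step $k$. The set $L_k(Q)$ contains a square
$Q'$ of side $\max(3,2A_k)$, all of whose points have height at least
$A_kR/2$. If $A_k\ge1/\rho$, consider the single square $P=Q'$ and the
map $\ta_P=L_k^{-1}$. Otherwise $\al_k\le\rho$. Then we choose at least
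$\ka A_k^2$ non-overlapping squares of side $3$ in $Q'$, apply
Lemma~\ref{finger} to each of them, and compose the resulting transition
maps with $L_k^{-1}$.

In both cases we obtain finitely many squares $P$, each with its own
renormalization, and conformal maps $\ta_P:P\to Q$. The side of $P$ and
the heights of its points are at least $\ka/\rho$. The images
$\ta_P(P)$ are disjoint and have total area at least $\ka$. Moreover
$\max|\ta_P'|\le C\min|\ta_P'|$ and $|\ta_P'|\le C\rho$. It remains to
fill at least half of the area of each $P$ with disjoint squares $2Q_i$
of side $6$, and to note that $\ka/\rho\ge e^{R/20}$ and
$C\rho\le e^{-R/20}$ for $R$ large.
\end{proof}

We need three classical facts about a rational map of degree at least
two (see \cite{mil06}). It has only finitely many non-repelling cycles.
An orbit in the Fatou set either converges to an attracting or parabolic
cycle, or enters a Siegel disk or a Herman ring. Finally, if an open set
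meets the Julia set, then all its sufficiently high images cover the
Julia set.

\begin{theorem}\label{main}
If a rational map $f$ of degree at least two has a Cremer point $p$,
then $J_f$ has Hausdorff dimension two. More precisely, there are a
critical point $c$ and a number $A>1$ such that for every neighborhood
$V$ of $p$ the set $J_f\cap\om(c)\cap V$ carries a Borel probability
measure $\mu$ with
\[
\mu(B(z,t))\le C_V\,t^2A^{\log^*(1/t)}\qquad\text{for all $z$ and all }0<t<1.
\]
\end{theorem}

\begin{proof}
The first claim follows from the second by the mass distribution
principle. The limit set of a critical point of an iterate of $f$ is
contained in the limit set of a critical point of $f$. So we may assume
that $p$ is fixed. Since there are finitely many critical points, it
suffices to find $c$ separately for each $V$, with $A$ depending only on
$K$. After a M\"obius change of coordinate, possibly followed by complex
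conjugation, we may assume that $p=0$, that $f|_\D\in\cS$, that
$\D\subset V$, and that $\D$ contains no non-repelling periodic point
other than $0$.

\smallskip
\emph{The measure.} Take $R_0\ge160$ as in Lemma~\ref{step} and put
$R_{n+1}=e^{R_n/20}$. By induction $R_n\ge40\exp^n(4)$, where $\exp^n$
is the $n$-th iterate. Start with a box $(f|_\D,Q_0)$ of height $R_0$
and apply Lemma~\ref{step} repeatedly. At the $n$-th stage we get
finitely many boxes $(g,Q)$ of height $R_n$. For $n\ge1$ each of them
comes with a conformal map $\Theta:2Q\to Q_0$ which is a composition of
transition maps. Call the sets $\Theta(Q)$ the \emph{pieces of
generation $n$}. They are compact and pairwise disjoint, each lies in a
piece of the previous generation, and their diameters are at most
$5/R_n$. By the Koebe theorem $|\Theta'|$ has bounded distortion on $Q$.
So there is $A=A(K)>1$ such that the pieces of generation $n+1$ occupy a
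proportion at least $1/A$ of the area of each piece of generation $n$.

Give $Q_0$ mass $1$, and divide the mass of each piece among the pieces
of the next generation in it in proportion to their areas. This defines
a probability measure $\mu_0$ on the set $Z_0$ of points which lie in
pieces of all generations. The mass of a piece of generation $n$ is at
most $A^n$ times its area. Given $0<t<1$, let $n=\log^*(1/t)$. The
pieces of generation $n$ have diameter at most $t$. Those which meet a
disk of radius $t$ lie in the concentric disk of radius $2t$, so the
former disk has mass at most $4\pi t^2A^n$.

On $Q_0$ the map $\Exp$ is locally bi-Lipschitz and at most
four-to-one. Hence the image $\mu$ of $\mu_0$ is carried by the compact
set $Z=\Exp Z_0\subset V\setminus\{0\}$ and satisfies the inequality of
the theorem. In particular $\mu$ has no atoms.

\smallskip
\emph{The set $Z$ lies in $J_f$.} Let $(g,Q)$ be a box of the $n$-th
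stage. Since $|g(w)|\le2|w|$ on $\D_{1/10}$ and $R_n\ge n+1$, the points
of $\Exp Q$ stay in $\D_{1/10}$ for $n$ iterates of $g$. By (T1), the
whole forward $f$-orbit of each $z\in Z$ stays in $\D_{1/10}$. Suppose
that $z$ is in the Fatou set. By the choice of $\D$, its orbit cannot
converge to an attracting or parabolic cycle, and it cannot hit the
center of a Siegel disk. So the closure of the orbit contains a Jordan
curve which lies in a rotation domain and is invariant under an iterate
$f^k$. All images of this curve lie in $\ol{\D_{1/10}}$, and $f$ is
univalent on $\D$. Hence $f^k$ maps the Jordan domain inside the curve
conformally onto itself. This domain is then part of a Siegel disk and
contains its center, contrary to the choice of $\D$.

\smallskip
\emph{The measure is carried by the limit sets of critical points.} Let
$z\in Z$ be non-periodic. We show that $z$ belongs to the closure of the
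union of the critical orbits. For each $n$ choose a box $(g,Q)$ of the
$n$-th stage with $z\in\psi_n(Q)$, where $\psi_n=\Exp\circ\Theta$. The
set $\psi_n(2Q)$ shrinks to $z$ as $n\to\infty$. For $n$ large and
$\zeta\in Q$, the points $\psi_n(\zeta)$ and $\psi_n(\zeta+1)$ are
distinct, and by (T2) they are related for $f$. By countability and the
identity theorem there is $m_n\ge1$ such that one of the identities
\[
f^{m_n}(\psi_n(\zeta))=\psi_n(\zeta+1),\qquad
f^{m_n}(\psi_n(\zeta+1))=\psi_n(\zeta)
\]
holds on all of $Q$. Evaluate it at the center of $Q$ and apply the
Koebe theorem to $\Theta$. We obtain points $x_n\to z$ and $y_n\to z$
with
\[
f^{m_n}(x_n)=y_n,\qquad |(f^{m_n})'(x_n)|\le C .
\]
Since $z$ is not periodic, $m_n\to\infty$.

Suppose that a disk $B$ about $z$ misses the critical orbits; we may
assume that $0\notin B$. The branches of $f^{-m_n}$ on $B$ which take
$y_n$ to $x_n$ are univalent and omit the fixed point $0$. Their
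derivatives at $y_n$ are bounded away from zero. By the Koebe
one-quarter theorem, applied to their reciprocals, their images contain
a fixed neighborhood of $z$ for all large $n$. Thus $f^{m_n}$ maps this
neighborhood into $B$. This is impossible, since $z\in J_f$ and
$0\in J_f\setminus B$.

Periodic points and critical orbits form a countable set, which has
$\mu$-measure zero. Therefore $\mu$ is carried by the union of the sets
$\om(c)$ over the critical points $c$. One of these sets has positive
measure, and the normalized restriction of $\mu$ to it is the required
measure.
\end{proof}

\end{document}
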